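\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\bH}{\mathbf H}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Spd}{\mathrm{Spd}\,}
\newcommand{\et}{\mathrm{et}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cInd}{\textrm{c-Ind}}
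\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\title{Cohomology of compact Shimura varieties with coefficients in generic Serre weights and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

{\bf 1.1.}
The complex cohomology of a compact Shimura variety of dimension $d$, with coefficients of regular highest weight, is concentrated in degree $d$. Modulo a prime $p$ of good reduction, the basic coefficient systems are the Serre weights. Their highest weights are $p$-restricted, and these fill several alcoves as soon as the group has a simple factor of rank at least $2$.

Two kinds of vanishing theorems are known modulo $p$. Those of the first kind (\cite{MT}, \cite{LS}, \cite{LS2}) use Fontaine--Laffaille theory or the method of Deligne--Illusie, and are confined to the lowest alcove. Those of the second kind (\cite{CS}, \cite{Ko}, \cite{HL}, \cite{YZ}) allow any weight. However, they require localizing at a maximal ideal of the Hecke algebra which is generic at an auxiliary prime, and they concern \'etale cohomology only.

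Ortiz \cite{O} has proposed to formulate the weight part of Serre's conjecture by means of the de Rham cohomology of the special fibre. For unitary Shimura varieties and the Siegel threefold, he conjectures that this cohomology, localized at a generic non-Eisenstein maximal ideal, is concentrated in degree $d$ for generic weights in {\it every} restricted alcove (\cite{O}, Conj.~1.2). He also conjectures that it detects the same generic Serre weights as \'etale cohomology (\cite{O}, Conj.~1.1(2)). We prove both statements for all compact Shimura varieties of Hodge type, and we show that no localization is needed.

\vskip 5mm
\noindent{\bf 1.2.}
Let $(G,\mathfrak X)$ be a Shimura datum of Hodge type of dimension $d\geq1$, with $G^{\rm ad}$ anisotropic over $\Q$. Let $X^*\supset\Phi$ be the weight lattice and the roots of $G$, let $W$ be the Weyl group, $\rho$ the half-sum of the positive roots and $\mu$ the dominant Hodge cocharacter. Choose a finite set $\Xi$ of cocharacters which spans $X_*\otimes\Q$, contains $\mu$ and the coroots, and is stable under $W$ and under Galois. We put $\|x\|=\max_{\xi\in\Xi}|\langle x,\xi\rangle|$.

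Let $p$ be an odd prime, $\cG$ a reductive model of $G$ over $\Z_p$, and $K=\cG(\Z_p)K^p$ a level with $K^p$ neat. Put $k=\overline{\F}_p$ and $\cO=W(k)$. Let $\cX$ be the canonical model \cite{Ki} of level $K$, over $\cO$. It is smooth and projective \cite{MP}. We write $X$ for its special fibre and $\Sh$ for its geometric generic fibre.

An algebraic representation $V$ of $\cG_k$ defines a local system on $\Sh$, still denoted by $V$, and a bundle with integrable connection $\cV$ on $X$. For the simple module $L(\lambda)$ of highest weight $\lambda$, this bundle is denoted by $\cL(\lambda)$. We consider two conditions on a dominant weight $\lambda$:

\medskip
{\bf (Deep)$_\delta$} for every root $\alpha$, the distance from $\langle\lambda+\rho,\alpha^\vee\rangle$ to $p\Z$ is greater than $\delta$;

\medskip
{\bf (Size)$_h$} $\|\lambda\|\leq hp$.

\medskip\noindent
In the first case we say that $\lambda$ is $\delta$-deep. Such a weight exists only if $p>2\delta$.

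\vskip 5mm
\noindent{\bf 1.3.}
We can now state the results.

\begin{thm}\label{T1}
For every integer $h\geq1$ there is a constant $\delta$, depending only on $(G,\mathfrak X)$ and $h$, with the following property. For all $p$, $\cG$, $K^p$ and every dominant $\lambda$ satisfying {\bf (Deep)$_\delta$} and {\bf (Size)$_h$}:

(i) $H^i_{\dR}(X,\cL(\lambda))=0$ for $i\neq d$;

(ii) $H^i_{\et}(\Sh,L(\lambda))=0$ for $i\neq d$;

(iii) $H^d_{\dR}(X,\cL(\lambda))$ and $H^d_{\et}(\Sh,L(\lambda))$ have the same semisimplification as modules over the Hecke algebra of $K^p$.
\end{thm}

For a maximal ideal $\m$ of the spherical Hecke algebra, let $W_{\et}(\m)$, resp.\ $W_{\dR}(\m)$, be the set of $p$-restricted $\lambda$ such that $H^\bullet_{\et}(\Sh,L(\lambda))_\m\neq0$, resp.\ $H^\bullet_{\dR}(X,\cL(\lambda))_\m\neq0$.

\begin{thm}\label{T2}
There is a constant $\delta$, depending only on $(G,\mathfrak X)$, such that (i), (ii), (iii) hold whenever $\lambda$ is $\delta$-deep and $L(\lambda)$ is a composition factor of a dual Weyl module of $p$-restricted highest weight. In particular, for every $\m$, the sets $W_{\et}(\m)$ and $W_{\dR}(\m)$ contain the same $\delta$-deep weights.
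\end{thm}

{\bf Comments:}

1) The constant $\delta$ depends neither on $p$ nor on the level. Hence Theorem \ref{T2} applies to a proportion $1-O(1/p)$ of the Serre weights. It implies torsion-freeness for \'etale and crystalline cohomology (Corollary \ref{C1}).

2) For sufficiently regular weights which are small with respect to $p$, the vanishing is due to Lan and Suh \cite{LS}, \cite{LS2} in the PEL case, with explicit bounds. Beyond the lowest alcove, Ortiz \cite{O} proved the localized form of (i) for compact $U(2,1)$ Shimura varieties with $p$ split, and compared the two sets of weights in one upper alcove for $GSp_4$. He also obtained $W_{\et}(\m)\subset W_{\dR}(\m)$ in the compact case. To our knowledge the unlocalized statement (ii) is new as well outside the lowest alcove. A rational analogue, for completed cohomology, is due to Lan and Pan \cite{LP}.

3) Some bound on $\lambda$ is necessary, since de Rham cohomology is not concentrated in degree $d$ for arbitrarily large weights; see \cite{O}.

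4) We do not treat non-compact Shimura varieties, so the conjectures of \cite{O} remain open for the Siegel threefold and for isotropic unitary groups. We say nothing about weights close to a wall, which are included in \cite{O}, Conj.~1.1(1). We have not tried to optimize $\delta$.

\vskip 5mm
\noindent{\bf 1.4.}
Here is an outline of the proof. Prismatic cohomology with coefficients in $V=L(\lambda)$ is a complex over $k[[u]]$. Its generic fibre is \'etale cohomology. Its special fibre is the hypercohomology of a complex $C(V)$ of coherent sheaves on $X$, and is a Frobenius twist of de Rham cohomology. Outside the Fontaine--Laffaille range there may be $u$-torsion. We use three ingredients.
\begin{itemize}
\item Frobenius shows that the $u$-torsion is killed by $u^c$, with $c$ independent of $p$. Such torsion produces two Sen weights differing by at most $c$. So a class whose Sen weight is isolated modulo $p$ is accounted for by \'etale cohomology (Section 3.3).
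\item For suitable ample automorphic line bundles $\cW(\nu)$, the twist $C(V)\otimes\cW(\nu)$ is a sum of isolated Sen eigenspaces in the complexes attached to translates of $V$ (Section 3.4).
\item At an auxiliary prime $q$, the \'etale cohomology with a sufficiently regular Iwahori character vanishes below degree $d$ (Section 4).
\end{itemize}
Together they give the vanishing for $C(V)\otimes L^j$, $1\leq j\leq d+1$, where $L$ is the product of some $\cW(\nu)$ with the torsion line bundle defined by the character. As $L$ is globally generated, a Koszul complex removes the twist.

Several of these tools have precedents. The description of the weights modulo $p$ by nilpotent Lie algebra cohomology is found, for small weights, in \cite{MT} and \cite{PT}. Frobenius is used to bound $u$-torsion in \cite{LL}. The use of the Sen operator modulo $p$ originates with Drinfeld and Bhatt--Lurie \cite{BL}; see \cite{GaL} and \cite{BGK} for crystalline representations. Twists by line bundles are traded for translation functors, in characteristic zero, in \cite{LP}. Section 4 follows the strategy of \cite{Ko} and uses the filtration by Schubert cells familiar from \cite{Ha}.

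\section{Automorphic bundles and modular representations}

\subsection{Line bundles}

Fix a Hodge embedding. By Zarhin's trick we may assume that it provides, at every level, a principally polarized abelian scheme $f:A\rightarrow\cX$ of a fixed dimension $g$. The map from $\cX$ to the Siegel moduli stack is unramified (\cite{Ki}, Prop.~2.3.5). Let $\bH$ be the representation corresponding to the first cohomology of $A$.

Every representation $V$ is graded by $\mu$, say $V=\bigoplus V_n$. We normalize $\mu$ so that the Hodge filtration of $\cV$ is modelled on the subspaces $\bigoplus_{m\geq n}V_m$. Thus $\bH=\bH_0\oplus\bH_1$ and $\g=\g_{-1}\oplus\g_0\oplus\g_1$. Let $M$ be the centralizer of $\mu$ and $W_M$ its Weyl group. Put $\n=\g_{-1}$; it is abelian of dimension $d$. The Hodge filtration defines an $M$-torsor on $X$, hence an exact tensor functor $\cW$ from $M$-modules to vector bundles, with $\gr^n\cV=\cW(V_n)$.

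The line bundle $\omega=\cW(\det\bH_1)$ is ample, and $\omega^a$ is globally generated for an integer $a\geq1$ depending only on $g$ (\cite{FC}, V.2). Let $\eta$ be the weight of $(\det\bH_1)^a$, and let $\gamma$ be the sum of the roots in $\g_1$. Both are characters of $M$ and are dominant for $G$. In characteristic zero, $\det\bH_1$ is the piece of highest $\mu$-weight of $\bigwedge^g\bH$, and its stabilizer has Lie algebra $\g_0\oplus\g_1$ because $\bH$ is faithful. Therefore
\begin{equation}\label{eta}
1\leq\langle\eta-v\eta,\mu\rangle\leq2\|\eta\|\qquad\text{for }v\in W,\ v\notin W_M.
\end{equation}
The next lemma is a known application of Frobenius (compare \cite{Ke}).

\begin{lem}\label{gg}
Let $Z$ be smooth and projective of dimension $d$ over $k$. Let $\cA$ be an ample globally generated line bundle and $\cN$ a line bundle of finite order. Then $\Omega^d_Z\otimes\cA^N\otimes\cN$ is globally generated for $N>d$.
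\end{lem}

\pf By the trace of Frobenius, this bundle is a quotient of the sheaf $F^e_*(\Omega^d_Z\otimes(\cA^N\otimes\cN)^{p^e})$. For $e$ large and $1\leq i\leq d$, Serre's theorem gives $H^i(Z,\Omega_Z^d\otimes\cA^{(N-i)p^e}\otimes\cN^{p^e})=0$. So the sheaf is $0$-regular with respect to $\cA$, hence globally generated.\qed

\subsection{Two lemmas on modular representations}

From now on $p>p_0$, where $p_0$ depends only on $G$ and is chosen so that $p>|W|$, the group $X^*/\Z\Phi$ has no $p$-torsion, and the Harish-Chandra homomorphism identifies $U(\g_k)^{\cG_k}$ with the $W$-invariant polynomials (\cite{J2}, Th.~9.3).

We say that a $\cG_k$-module is {\it linked to} $\lambda$ if the highest weights of its composition factors lie in the orbit of $\lambda$ under the dot action of $W\ltimes p\Z\Phi$. Every module is the direct sum of its components linked to the various orbits (\cite{J}, II.6.17 and II.7.3).

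Put $\rho'=\rho-\gamma$. It is the half-sum of the positive system formed by the positive roots of $M$ and the roots in $\n$. For $x\in\rho+X^*$, let $[x]$ be the orbit of $x$ under $W_M\ltimes p\Z\Phi$, and put
$$s(x)=\langle x-\rho',\mu\rangle\in\Z/p\Z .$$
We say that the simple $M$-module of highest weight $\kappa$ has {\it class} $[\kappa+\rho']$. By the linkage principle for $M$, every $M$-module $N$ is the direct sum of its components $N_{[x]}$ of given class. The $\mu$-weights of $N_{[x]}$ are congruent to $s(x)$.

\begin{lem}\label{CO}
If $V$ is linked to $\lambda$, the classes occurring in $H^\bullet(\n,V)$ are of the form $[w(\lambda+\rho)]$ with $w\in W$.
\end{lem}

\pf This is the argument of Casselman and Osborne \cite{CO}. An element $z\in U(\g_k)^{\cG_k}$ can be written $z=z_M+z'$, with $z_M\in U(\g_0)^M$ and $z'\in U(\g_k)\n$. Both $z$ and $z_M$ act on the $\delta$-functor $H^\bullet(\n,-)$ on $\g_k$-modules, and they agree in degree $0$. This $\delta$-functor is universal, since $U(\g_k)$ is free over $U(\n)$. So they agree in all degrees. Comparing their eigenvalues on a composition factor of highest weight $\kappa$, we find $w\in W$ with $\kappa+\rho'-w(\lambda+\rho)\in pX^*$. This element also lies in $\Z\Phi$, hence in $p\Z\Phi$.\qed

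Let now $V=L(\lambda)$, and let $\nu$ be a character of $M$ which is dominant for $G$. Put $Y=L(\nu)$. Its piece of highest $\mu$-weight is the line $\nu$. Projection onto this line is a map $V\otimes Y\rightarrow V\otimes\nu$ which commutes with $M$ and $\n$. For $w\in W$, put
$$x_w=w(\lambda+\rho)+\nu,$$
and let $V_w$ be the component of $V\otimes Y$ linked to $\lambda+w^{-1}\nu$. Both $[x_w]$ and $V_w$ depend only on the coset $W_Mw$.

\begin{lem}\label{transl}
If $\lambda$ is $\delta$-deep and $2\|\nu\|\leq\delta$, the natural map
$$\bigoplus_{w\in W_M\backslash W}H^\bullet(\n,V_w)_{[x_w]}\longrightarrow H^\bullet(\n,V)\otimes\nu$$
is an isomorphism.
\end{lem}

\pf Put $y=\lambda+\rho$. For $w_1,w_2\in W$, $\xi\in\Z\Phi$ and $\|\varepsilon\|\leq\delta$, we have
\begin{equation}\label{rigid}
w_1y=w_2y+p\xi+\varepsilon\quad\Longrightarrow\quad w_1=w_2,\ \xi=\varepsilon=0 .
\end{equation}
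Indeed $w_2y$ and $w_2y+\varepsilon$ lie in the same alcove, and $W\ltimes p\Z\Phi$ acts freely on alcoves.

By Lemma \ref{CO}, the target is the sum of its components of class $[x_w]$. By (\ref{rigid}), distinct cosets give distinct classes.

Let $Y'$ be the kernel of $Y\rightarrow\nu$. It is filtered by the $M$-modules $Y_n$, $n<\langle\nu,\mu\rangle$, with trivial action of $\n$. So each composition factor of $H^\bullet(\n,V\otimes Y')$ occurs in some $H^\bullet(\n,V)\otimes Y_n$. By Lemma \ref{CO} and Brauer's formula for tensor products, its class is $[w'y+\nu']$, where $w'\in W$ and $\nu'\neq\nu$ is a weight of $Y$. Applying (\ref{rigid}) with $\varepsilon=\nu-\nu'$, we see that this is never $[x_w]$. The long exact sequence gives
$$H^\bullet(\n,V\otimes Y)_{[x_w]}\cong(H^\bullet(\n,V)\otimes\nu)_{[x_w]}.$$
Finally $x_w=w(\lambda+w^{-1}\nu+\rho)$. By Lemma \ref{CO}, only the component $V_w$ contributes to the left-hand side.\qed

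\section{Prismatic cohomology with automorphic coefficients}

\subsection{Recollections}

We write $I$ for the Hodge--Tate ideal and $\{n\}$ for Breuil--Kisin twists. We use the following results.

\medskip
{\bf (P1)} (\cite{IKY}, Theorems A, B and F.) The absolute prismatic site of the completion of $\cX$ carries a $\cG$-torsor with Frobenius of type $\mu$, which underlies an $F$-gauge. It is compatible with the prime-to-$p$ Hecke correspondences. Its \'etale and crystalline realizations are the usual ones.

Hence each representation $V$ of $\cG_k$ gives a crystal $E(V)$ of locally free $\cO_\Delta/p$-modules, and $E(\bH)=R^1f_*\cO_\Delta/p$. If $V$ is defined over $\F_p$ and has $\mu$-weights in $[a,b]$, then $E(V)$ is an $F$-crystal of height in $[a,b]$.

\medskip
{\bf (P2)} (The conjugate filtration of an $F$-gauge, \cite{Bh}; it is called the weight filtration in \cite{GL}.) The crystal $\overline E(V)=E(V)/I$ has a finite increasing filtration, functorial in $V$ and compatible with tensor products, with
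$$\gr_n\overline E(V)=\cW(V_n)\otimes\overline{\cO}_\Delta\{-n\}.$$
For $V=\bH$ it is the Hodge--Tate filtration of $A$ over $\cX$.

\medskip
{\bf (P3)} (\cite{GL}; \cite{GR}, Th.~6.1 and 6.4.) Coherent crystals on $\cO$ form an abelian category, and evaluation at the prism $(\cO[[u]],(u-p))$ is exact and faithful. The direct image $\cD(V)$ of $E(V)$ is a perfect complex of crystals on $\cO$. We denote by $D^i(V)$ its cohomology crystals and also their values, which are finite $k[[u]]$-modules. We denote by $\overline D^i(V)$ the cohomology of its derived reduction modulo $I$. For $V_0$ defined over $\F_p$, there are functorial isomorphisms
\begin{align}
D^i(V_0)\otimes_{k[[u]]}k((u))^{\rm sep}&\cong H^i_{\et}(\Sh,V_0)\otimes_{\F_p}k((u))^{\rm sep},\label{et}\\
\varphi^*\overline D^i(V_0)&\cong H^i_{\dR}(X,\cV_0).\label{dR}
\end{align}

{\bf (P4)} (\cite{GL}, Th.~1.1.) If $E$ is an $I$-torsion free coherent $F$-crystal of height in $[0,b]$, the Frobenius $\varphi^*D^i\rightarrow D^i$ on its $i$th direct image has an inverse up to multiplication by $I^{i+b}$. The crystal $E$ may be killed by $p$.

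\medskip
{\bf (P5)} (\cite{BL}, Th.~3.5.8 and Sect.~4.7; \cite{BL2}; \cite{AHL}.) A coherent crystal on $\cO$ killed by $(p,I)$ carries a functorial Sen operator $\Theta$, with $\Theta^p-\Theta$ nilpotent. Its {\it weights} are the eigenvalues of $-\Theta$; they lie in $\Z/p\Z$. Twisting by $\{-1\}$ adds $1$ to the weights.

The direct image of $\overline E(V)$ to the Zariski site of $X$ is a complex $C(V)$ of $\cO_X$-modules with an $\cO_X$-linear Sen operator, and $H^i(X,C(V))=\overline D^i(V)$. Its formation commutes with finite \'etale change of level. For a vector bundle $\cE$ on $X$, the $j$th direct image of $\cE\otimes\overline{\cO}_\Delta\{-n\}$ is $\cE\otimes\Omega^j_X\{-n-j\}$ (\cite{BS}, Th.~6.3), which has weight $n+j$.

\medskip
It follows that $C(V)$ is the direct sum of its generalized eigenspaces $C(V)_s$, of weight $s\in\Z/p\Z$.

Any $V$ is defined over a finite field $\F\subset k$. Let $V_0$ be the underlying $\F_p$-representation. Then $V_0\otimes k$ is the sum of the Galois conjugates $V^{\varphi^j}$, and $V$ is the summand on which $\F$ acts through its inclusion in $k$. So (\ref{et}) gives ${\rm rank}\,D^i(V)=\dim_kH^i_{\et}(\Sh,V)$. The same holds for the isotypic components under a group of order prime to $p$ acting on the level. The conjugates of $L(\lambda)$ are the $L(\varphi^j\lambda)$, and $\varphi$ preserves {\bf (Deep)$_\delta$} and {\bf (Size)$_h$}.

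\subsection{The weights of $C(V)$}

\begin{pro}\label{ss}
We have $\Omega_X^d\cong\cW(\gamma)$. There is a $\Theta$-equivariant spectral sequence of sheaves, functorial in $V$, which converges to the cohomology sheaves of $C(V)$ and has
$$E_2=\cW(H^\bullet(\n,V)).$$
The part of $\mu$-weight $n$ of $E_2$ has Sen weight $n$.
\end{pro}

\pf Take the spectral sequence of the filtration (P2). By (P5),
$$E_1=\bigoplus_{n,j}\cW(V_n)\otimes\Omega^j_X,$$
and the term of index $(n,j)$ has weight $n+j$. The differential $d_1$ is linear over $\Omega_X^\bullet$, so it is determined by maps $\theta:\cW(V_n)\rightarrow\cW(V_{n-1})\otimes\Omega^1_X$. These are functorial in $V$ and obey the Leibniz rule on tensor products. By Tannakian duality they come from a single linear map $\theta:T_X\rightarrow\cW(\n)$.

Take $V=\bH$. The Hodge--Tate complex of $A$ over $\cO$ can be computed in two steps, first relative to $\cX$. By functoriality of the Hodge--Tate comparison, this exhibits its first cohomology sheaf as the extension
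$$0\rightarrow f^*\Omega^1_X\rightarrow\Omega^1_A\rightarrow\Omega^1_{A/X}\rightarrow0.$$
So $\theta:f_*\Omega^1_{A/X}\rightarrow R^1f_*\cO_A\otimes\Omega^1_X$ is, up to sign, the connecting map of this extension, that is, the Kodaira--Spencer map. Since $X$ is unramified over the Siegel moduli stack, $T_X\rightarrow\cW(\n)$ is injective on every fibre. Both sides have rank $d$, so it is an isomorphism.

We use it to identify $\Omega^j_X$ with $\cW(\bigwedge^j\n^\vee)$. Then $\Omega^d_X=\cW(\gamma)$, and $(E_1,d_1)$ is the image under $\cW$ of the Chevalley--Eilenberg complex $V\otimes\bigwedge^\bullet\n^\vee$.\qed

\subsection{Torsion}

Put $c=3(h+1)+d$.

\begin{lem}\label{expo}
If all weights of $V$ have norm at most $(h+1)p$, then $u^c$ kills the torsion of $D^i(V)$ for all $i$.
\end{lem}

\pf We may replace $V$ by $V_0$, since the norm is Galois invariant. After a Breuil--Kisin twist, $E(V_0)$ has height in $[0,b]$ with $b=2(h+1)p$. Let $e$ be the least integer such that $u^e$ kills the torsion $T$ of $D^i(V_0)$. The least such integer for $\varphi^*T$ is $pe$. By (P4), multiplication by $u^{i+b}$ on $\varphi^*T$ factors through $T$. So $pe\leq e+i+b$. As $i\leq2d$ and $p\geq3$, this gives $e\leq c$.\qed

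\begin{lem}\label{isol}
Let $\cD$ be a direct summand of $\cD(V)$, with cohomology $D^j$, and let $\overline D^j$ be the cohomology of its reduction. Assume that $u^c$ kills the torsion of all the $D^j$. Let $s\in\Z/p\Z$ be such that none of $s\pm1,\ldots,s\pm c$ is a weight of $\overline D^\bullet$. Then
$$\dim_k(\overline D^i)_s\leq{\rm rank}\,D^i\qquad\text{for all }i.$$
\end{lem}

\pf Let $T^j=D^j[I^c]$ be the torsion subcrystal. We have $T^j/I\subset D^j/I$, and exact sequences of crystals
$$0\rightarrow D^j/I\rightarrow\overline D^j\rightarrow T^{j+1}[I]\{1\}\rightarrow0 .$$
For $T=T^j$ and $1\leq a\leq c$, put
$$A_a=T[I^a]\big/\big(T[I^{a-1}]+I\cdot T[I^{a+1}]\big).$$
The images of the $T[I^a]$ filter $T/I$ with graded pieces $A_a$. The subcrystals $I^{a-1}T[I^a]$ filter $T[I]$, and multiplication by $I^{a-1}$ identifies the graded pieces with $A_a\{a-1\}$. Both assertions can be checked on values, which are sums of modules $k[u]/u^a$.

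Let $t$ be a weight of $A_a$. Then $t$ is a weight of $\overline D^j$ and $t-a$ is a weight of $\overline D^{j-1}$. The hypothesis excludes both $t=s$ and $t-a=s$. So $s$ is a weight neither of $T^j/I$ nor of $T^j[I]\{1\}$, for any $j$. Hence $(\overline D^i)_s$ is the part of weight $s$ of $(D^i/T^i)/I$. The latter space has dimension ${\rm rank}\,D^i$.\qed

\subsection{Twisting by automorphic line bundles}

We return to $V=L(\lambda)$, $\nu$, $x_w$ and $V_w$ as in Section 2.2, and introduce a separation condition:

\medskip
{\bf (Sep)} for $w,w'\in W$ with $W_Mw\neq W_Mw'$, the integer
$$\langle w'(\lambda+\rho+w^{-1}\nu)-x_w,\ \mu\rangle$$
is not congruent modulo $p$ to an integer in $[-c,c]$.

\begin{pro}\label{twist}
Assume {\bf (Deep)$_\delta$}, {\bf (Size)$_h$}, {\bf (Sep)} and $2\|\nu\|\leq\delta$. Let $X''\rightarrow X'$ be a cyclic covering of degree prime to $p$, given by two levels which are hyperspecial at $p$, and let $\chi$ be a $k$-valued character of its group. Then for all $i$,
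$$\dim H^i(X'',C(V)\otimes\cW(\nu))^\chi\ \leq\sum_{w\in W_M\backslash W}\dim H^i_{\et}(\Sh'',V_w)^\chi .$$
\end{pro}

\pf By (P2), the last graded piece of $\overline E(Y)$ is a quotient, equal to $\cW(\nu)$ up to a Breuil--Kisin twist. This gives a filtered map from $\overline E(V\otimes Y)$ to a twist of $\overline E(V)\otimes\cW(\nu)$, and hence a morphism
\begin{equation}\label{qis}
\bigoplus_{w\in W_M\backslash W}C(V_w)_{s(x_w)}\longrightarrow C(V)\otimes\cW(\nu).
\end{equation}
By Lemma \ref{CO}, the classes in $H^\bullet(\n,V_w)$ are the $[w'(\lambda+\rho+w^{-1}\nu)]$. Such a class is $[x_w]$ if $w'\in W_Mw$. Otherwise, by {\bf (Sep)}, its weight differs from $s(x_w)$ by none of $0,\pm1,\ldots,\pm c$. We draw two conclusions from Proposition \ref{ss}.

First, the part of weight $s(x_w)$ of the $E_2$-term for $V_w$ is the image under $\cW$ of $H^\bullet(\n,V_w)_{[x_w]}$. So, by Lemma \ref{transl}, (\ref{qis}) induces an isomorphism on $E_2$-terms. It is therefore a quasi-isomorphism.

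Second, none of $s(x_w)\pm1,\ldots,s(x_w)\pm c$ is a weight of $\overline D^\bullet(V_w)$, at any level. The weights of $V_w$ have norm at most $hp+\|\nu\|\leq(h+1)p$. So Lemmas \ref{expo} and \ref{isol} apply to the $\chi$-part of $\cD(V_w)$ at the level of $X''$, and they give
$$\dim H^i(X'',C(V_w)_{s(x_w)})^\chi\leq\dim H^i_{\et}(\Sh'',V_w)^\chi .$$
It remains to sum over $w$.\qed

\section{Vanishing at an auxiliary prime}

Let $q\neq p$ be an odd prime such that $G_{\Q_q}$ is split and $K=K_qK^q$ with $K_q$ hyperspecial. Let $T\subset B=TU$ be a split maximal torus and a Borel subgroup of the corresponding model over $\Z_q$, and let $J\subset K_q$ be the Iwahori subgroup. Let $\Lambda$ be a finite field of characteristic $p$. A character $\chi:T(\F_q)\rightarrow\Lambda^\times$ is also viewed as a character of $J$. We assume:

\medskip
{\bf (Reg)} the characters $\chi\circ\xi$ of $\F_q^\times$, for $\xi\in W\mu$, are pairwise distinct.

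\begin{pro}\label{aux}
Under {\bf (Reg)}, for every representation $V$ of $\cG_k$,
$$H^i_{\et}(\Sh_{K^qJ},V\otimes\chi)=0\qquad\text{for }i<d.$$
\end{pro}

Results of this type are proved in \cite{HL} under assumptions on $G$ and on the primes. We give a direct argument for the case we need, in the formalism of \cite{Sc} and \cite{FS}. In this section $C$ is a completed algebraic closure of $\breve\Q_q$, and we abbreviate $G(\Q_q)$ to $G$ in the notation for induced representations, and similarly for $B$ and $T$.

\subsection{A local statement}

Let $\Fl$ be the flag variety over $\Q_q$ which is the target of the Hodge--Tate period map, and let ${\rm BL}:\Fl\rightarrow\Bun_G$ be the Beauville--Laszlo map. For $b\in B(G)$, the bundle $\cE_b$ on the Fargues--Fontaine curve is defined over $\Spd\overline{\F}_q$. Let $\cM_b\rightarrow\Spd\breve\Q_q$ be the fibre of ${\rm BL}$ above it. It classifies untilts, together with modifications of the given minuscule type from the trivial bundle to $\cE_b$. It is a $G(\Q_q)$-torsor over an open subset $\cA_b$ of a flag variety.

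A smooth $\Lambda$-representation $\pi$ of $G(\Q_q)$ thus defines a sheaf on $\cA_b$. We put $H(\pi)=H_c^\bullet(\cA_{b,C},\pi)$. The inertia group ${\rm Gal}(C/\breve\Q_q)$ acts on it.

\begin{lem}\label{local}
Assume {\bf (Reg)}, and assume that $\cE_b$ is not the image under ${\rm BL}$ of a point of $\Fl(\Q_q)$. Then $H_c^\bullet((\cM_b/J)_C,\chi)=0$.
\end{lem}

\pf The group in question is $H(\cInd_J^G\chi)$. We proceed in three steps.

\medskip
1) Put $\tau_\chi=\cInd_{T(\Z_q)}^{T}\chi$. For every $w\in W$ we have
\begin{equation}\label{types}
\cInd_J^G\chi\cong\cInd_J^G(w\chi)\cong\Ind_B^G\tau_{w\chi}.
\end{equation}
The first isomorphism holds because Harish-Chandra induction for $G(\F_q)$ does not depend on the Borel subgroup when $q$ is invertible in $\Lambda$ \cite{HoL}. For the second, let $J_+$ be the pro-$q$ radical of $J$, and $T_+=T(\Q_q)\cap J_+$. The Hecke operators $J_+tJ_+$, $t\in T(\Q_q)$, are invertible over $\Lambda$. So Jacquet's lemma gives $\pi^{J_+}\cong(\pi_U)^{T_+}$ for every smooth $\pi$ (see \cite{Vi}). We apply this to $\pi=C_c^\infty(G(\Q_q))$ and take coinvariants under $T(\F_q)$ twisted by $w\chi$.

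\medskip
2) We have $H(\Ind_B^G\tau_\chi)=H_c^\bullet(N_C,\tau_\chi)$, where $N=\cM_b/B(\Q_q)$. The diamond $N$ classifies an untilt, a $B$-bundle $\cP$ which is trivial at geometric points, and a modification from $\cP\times^BG$ to $\cE_b$. The Schubert cells of $\Fl$ define a finite stratification of $N$ by locally closed subsets $N_\xi$, indexed by $\xi\in W\mu$. The closed cell, of index $\xi_0$ say, is a rational point of $\Fl$. So $N_{\xi_0}$ is empty, by the assumption on $b$.

The Schubert cells are the traces on $\Fl$ of the semi-infinite orbits (\cite{FS}, VI.3). Hence, on $N_\xi$, the modification comes from a unique modification from $\cP$ to a $B$-reduction $\cP'$ of $\cE_b$. On the associated $T$-bundles it has type $\pm\xi$, with a sign independent of $\xi$. Let $R_\xi$ be the space of $B$-reductions of $\cE_b$ whose $T$-bundle has the corresponding degree. It is defined over $\Spd\overline{\F}_q$, and its structure map is compactifiable, representable in locally spatial diamonds and locally of finite transcendence degree (\cite{FS}, IV.4). We obtain a map
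$$r:N_\xi\longrightarrow R_\xi\times\Spd\breve\Q_q .$$
Given $\cP'$ and the untilt, the possible modifications back to $\cP$ form a Schubert cell in the opposite flag variety. Each resulting $\cP$ is geometrically trivial, since its $T$-bundle has degree $0$ and the structure sheaf of the curve has no $H^1$. So $r$ is a bundle of affine spaces, of some dimension $m$, and $Rr_!\Lambda=\Lambda(-m)[-2m]$.

The $T(\Q_q)$-torsor on $N_\xi$ given by $\cP$ is the product of two torsors. One is the torsor on $R_\xi$ given by the $T$-bundle of $\cP'$. The other is the push-out along $\pm\xi$ of the Lubin--Tate torsor on $\Spd\breve\Q_q$, which is given by the cyclotomic character (\cite{FS}, II.2). Let $\epsilon$ be the cyclotomic character modulo $q$; it maps inertia onto $\F_q^\times$. Since $T(\Z_q)$ acts on $\tau_\chi$ through $\chi$, the projection formula gives
$$H_c^\bullet(N_{\xi,C},\tau_\chi)\cong H_c^{\bullet-2m}(R_{\xi,C},\tau_\chi)(-m)\otimes(\chi\circ\xi\circ\epsilon^{\pm1}).$$
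Inertia acts trivially on the Tate twist, as $p\neq q$. It also acts trivially on $H_c^\bullet(R_{\xi,C},\tau_\chi)$. Indeed, by base change this comes from an object of $D_{\et}(\Spd\overline{\F}_q,\Lambda)$, and that category is $D(\Lambda)$ (\cite{FS}, V.1.1).

Thus $H(\Ind_B^G\tau_\chi)$ has a finite filtration on whose graded pieces inertia acts by characters $\chi\circ\xi\circ\epsilon^{\pm1}$, with $\xi\neq\xi_0$.

\medskip
3) Suppose that $H(\cInd_J^G\chi)\neq0$. By 1) and 2), it contains an eigenvector of inertia with character $\chi\circ\xi\circ\epsilon^{\pm1}$ for some $\xi$. Choose $w$ such that $(w\chi)\circ\xi_0=\chi\circ\xi$. By (\ref{types}) and step 2) applied to $w\chi$, this character equals $(w\chi)\circ\xi'\circ\epsilon^{\pm1}$ for some $\xi'\neq\xi_0$. This contradicts {\bf (Reg)}.\qed

\subsection{Proof of Proposition \ref{aux}}

We may shrink the level at $p$ so that $V$ becomes constant, and conclude by the Hochschild--Serre spectral sequence. Condition {\bf (Reg)} also holds for $\chi^{-1}$. By Poincar\'e duality, it is therefore enough to prove that $H^i(S,\chi)=0$ for $i>d$, where $S$ is the adic space over $C$ attached to $\Sh_{K^qJ}$, for an arbitrary neat $K^q$.

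The universal abelian variety has good reduction at every point of $S$ \cite{MP}. By \cite{DHKZ}, Theorem I, there is a v-stack $\Igs$ over $\Bun_G$ and a $G(\Q_q)$-equivariant identification of the Shimura variety of infinite level at $q$ with $\Igs\times_{\Bun_G}\Fl$. We obtain a map $\beta:S\rightarrow\Igs\times\Spd C$, whose geometric fibres are base changes of the spaces $\cM_b/J$. It is the composite of a separated \'etale map and of the flag bundle of modifications. Hence $\beta^!\Lambda\cong\Lambda(d)[2d]$.

Let $S^\circ\subset S$ be the preimage of the open locus where the vector bundle $\cE_b(\bH)$ is not ordinary. Let $Z$ be its complement. Rational points of $\Fl$ give ordinary bundles. So Lemma \ref{local} and base change show that $R\beta_!\chi=0$ over this open locus. By adjunction,
$$R\Gamma(S^\circ,\chi^{-1})(d)[2d]=R{\rm Hom}(\chi|_{S^\circ},\beta^!\Lambda)=0 .$$
By Poincar\'e duality on $S^\circ$, we get $R\Gamma_c(S^\circ,\chi)=0$. Hence $H^i(S,\chi)=H^i(Z,\chi)$.

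The set $Z$ consists of the points whose rank one generization has ordinary reduction (\cite{CS}, Prop.~4.2.6). Lift a large power of the Hasse invariant to a section $\sigma$ of a power of $\omega$, on the projective model of hyperspecial level at $q$. Then $Z$ is the intersection, over rational $t>0$, of the subsets $S_t=\{|\sigma|\geq|q|^t\}$. These are affinoids, because $\omega$ is ample on that model. So $H^i(Z,\chi)=\varinjlim_tH^i(S_t,\chi)$ (\cite{Sc}, Prop.~14.9). This vanishes for $i>d$ by Artin vanishing for affinoids (\cite{BM}, Sect.~7).\qed

\section{Proof of Theorem \ref{T1}}

\subsection{Choice of the constants}

Put $R=(2c+1)(d+1)|W|^2+1$ and
$$\delta=p_0+2(d+1)\big(\|\gamma\|+(d+R)\|\eta\|\big).$$
Let $\lambda$ satisfy {\bf (Deep)$_\delta$} and {\bf (Size)$_h$}, and put $V=L(\lambda)$. Recall that $p>2\delta$. For $d<N\leq d+R$ and $1\leq j\leq d+1$, the weight $\nu=j(\gamma+N\eta)$ is a dominant character of $M$ with $2\|\nu\|\leq\delta$.

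\medskip\noindent
{\bf Claim:} There is an $N$ in this range such that {\bf (Sep)} holds for the $d+1$ weights $j(\gamma+N\eta)$.

\medskip
\pf Fix $j,w,w'$, with $v=w'w^{-1}\notin W_M$. As a function of $N$, the integer in {\bf (Sep)} is a constant minus $jN\langle\eta-v\eta,\mu\rangle$. By (\ref{eta}), its $R$ values are distinct and lie in an interval of length at most $2(d+1)R\|\eta\|<p$. So they are distinct modulo $p$, and at most $2c+1$ values of $N$ are excluded. There are at most $(d+1)|W|^2$ triples $(j,w,w')$.\qed

We fix such an $N$.

\subsection{Choice of the auxiliary level}

Choose a prime $\ell\neq p$ with $\ell>d+1$, so large that some homomorphism $X_*\rightarrow\Z/\ell\Z$ is injective on $W\mu$. By Chebotarev's theorem there is a prime $q\equiv1\pmod{p\ell}$ as in Section 4. We get a character $\chi$ of $T(\F_q)=X_*\otimes\F_q^\times$, of order $\ell$, such that $\chi^{\pm j}$ satisfies {\bf (Reg)} for $1\leq j\leq d+1$.

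Let $X'$ and $X''$ be the special fibres at $p$ of levels $K^qJ$ and $K^q\ker(\chi|_J)$. The finite \'etale map $X'\rightarrow X$ has degree $\sum_{w\in W}q^{l(w)}\equiv|W|\pmod p$, which is prime to $p$. The covering $X''\rightarrow X'$ is cyclic of degree $\ell$. Let $\cN$ be the $\chi$-part of the direct image of $\cO_{X''}$; it is a line bundle of order dividing $\ell$. On $X'$, put
$$L=\cW(\gamma+N\eta)\otimes\cN\cong\Omega^d_{X'}\otimes(\omega^a)^N\otimes\cN .$$
By Lemma \ref{gg}, $L$ is globally generated.

\subsection{End of the proof}

For $1\leq j\leq d+1$, the group $H^i(X',C(V)\otimes L^j)$ is the $\chi^j$-part of $H^i(X'',C(V)\otimes\cW(j(\gamma+N\eta)))$. Propositions \ref{twist} and \ref{aux} therefore give
\begin{equation}\label{van}
H^i(X',C(V)\otimes L^j)=0\qquad\text{for }i<d,\ 1\leq j\leq d+1 .
\end{equation}
Choose $d+1$ sections of $L$ with no common zero. Their Koszul complex
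$$0\rightarrow\cO_{X'}\rightarrow L^{\oplus(d+1)}\rightarrow(L^2)^{\oplus\binom{d+1}2}\rightarrow\cdots\rightarrow L^{d+1}\rightarrow0$$
is exact. Tensoring it with $C(V)$, we see that $H^i(X',C(V))$ is filtered by subquotients of sums of the groups $H^{i-j+1}(X',C(V)\otimes L^j)$. By (\ref{van}), it vanishes for $i<d$. Since the degree of $X'$ over $X$ is prime to $p$, we conclude that
$$\overline D^i(V)=H^i(X,C(V))=0\qquad\text{for }i<d.$$

This applies to all Galois conjugates of $V$, hence to $V_0$. By (\ref{dR}), $H^i_{\dR}(X,\cV_0)=0$ for $i<d$. The dual $V^\vee$ satisfies the same hypotheses as $V$. So Poincar\'e duality for de Rham cohomology gives the vanishing for $i>d$. As $\cV$ is a summand of $\cV_0$, this proves (i).

Using (\ref{dR}) again, $\overline D^i(V_0)=0$ for $i\neq d$. By Nakayama's lemma, $D^i(V_0)=0$ for $i\neq d$, and $D=D^d(V_0)$ is free over $k[[u]]$. With (\ref{et}), this proves (ii).

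Finally, Frobenius identifies $\varphi^*D$ with a lattice in $D[1/u]$, stable under $\F$ and under the Hecke algebra. Let $D'$ be its summand on which $\F$ acts through the inclusion in $k$. By (\ref{dR}) and (\ref{et}), we have
$$D'/u\cong H^d_{\dR}(X,\cV),\qquad D'\otimes k((u))^{\rm sep}\cong H^d_{\et}(\Sh,V)\otimes_kk((u))^{\rm sep}.$$
So every Hecke operator has the same characteristic polynomial on the two cohomology groups. The Brauer--Nesbitt theorem gives (iii).\qed

\section{Application to Serre weights}

\noindent{\bf Proof of Theorem \ref{T2}:} We only have to control the central part of $\lambda$. Let $X^0$ be the group of characters of $\cG_k$, and let $\xi\in X^0$. The characters $p\xi$ and $\varphi\xi$ agree on $\cG(\F_p)$, so they define the same local system. They also define the same line bundle with connection. Indeed, the Hodge and conjugate filtrations attached to a character have a single jump, so Frobenius gives a horizontal and Hecke equivariant isomorphism
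$$\cL(p\xi)=F^*\cL(\xi)\cong\cL(\varphi\xi).$$
Hence adding an element of $(p-\varphi)X^0$ to $\lambda$ changes neither cohomology group. It does not affect {\bf (Deep)$_\delta$} either.

A $p$-restricted weight is at distance $O(p)$ from $X^0\otimes\mathbb R$, and every point of that space is at distance $O(p)$ from the lattice $(p-\varphi)X^0$. The implied constants depend only on $G$ and $\Xi$. So there is an $h$, depending only on the datum, such that every $p$-restricted weight satisfies {\bf (Size)$_h$} after such a change. The same bound then holds for all weights of the corresponding dual Weyl module. We conclude by Theorem \ref{T1}. The assertion about $\m$ follows from (i), (ii) and (iii).\qed

\begin{cor}\label{C1}
Let $\delta$ be as in Theorem \ref{T2}.

(a) Let $\mathbf V$ be the dual Weyl module over $\cO$ of a $\delta$-deep $p$-restricted weight, and let $\mathcal V$ be the associated bundle on $\cX$. Then $H^i_{\et}(\Sh,\mathbf V)$ and $H^i_{\dR}(\cX,\mathcal V)$ vanish for $i\neq d$ and are free over $\cO$ for $i=d$.

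(b) Let $\sigma$ be a continuous representation of $\cG(\Z_p)$ on a finite free module over the integers of a finite extension of $\Q_p$. Assume that the composition factors of its reduction, over $k$, are of the form $L(\lambda)$ with $\lambda$ $p$-restricted and $\delta$-deep. Then $H^\bullet_{\et}(\Sh,\sigma)$ is torsion free and concentrated in degree $d$.
\end{cor}

\pf In (a), the composition factors of $\mathbf V\otimes k$ are linked to its highest weight, so they are $\delta$-deep. In both cases, Theorem \ref{T2} and d\'evissage show that the cohomology with coefficients in the reduction is concentrated in degree $d$. The integral cohomology is computed by a perfect complex, and the assertions follow from Nakayama's lemma.\qed

\end{document}
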